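\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\Trig}{\mathcal{T}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
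\newtheorem{example}[theorem]{Example}

\title{Paley--Wiener spaces without an unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq 2$ and $1\leq p<\infty$, $p\neq 2$. We prove that the space of $L_p$ functions on $\R^d$ with spectrum in a ball, or in any bounded $C^1$ domain, has no unconditional basis. It is not isomorphic to $\ell_p$, nor to a complemented subspace of any Banach lattice. Quantitatively, every basis of the trigonometric polynomials with frequencies in the ball of radius $N$ has unconditional constant at least $c(\log N)^{\kappa(d-1)|1/p-1/2|}$ in $L_p$, where $\kappa>0$ is absolute. We deduce similar obstructions for sums of eigenfunctions on compact manifolds and for a translation-invariant subspace of $L_p$ of the circle.
\end{abstract}

\maketitle

\section{Introduction}

The Paley--Wiener space $\PW_p(\Omega)$ of a compact set $\Omega\subset\R^d$ consists of the functions in $L_p(\R^d)$ whose Fourier transform is supported in $\Omega$. These spaces are the setting of sampling theory, and the blocks from which Besov spaces are assembled \cite{Tri83}. By the Plancherel--P\'olya inequalities \cite{PP37}, restriction to a fine enough lattice embeds each of them in $\ell_p$. We study the basis problem for them: is $\PW_p(\Omega)$ isomorphic to $\ell_p$, and if not, does it at least have an unconditional basis?

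When the boundary is flat and $1<p<\infty$, the answer is classical.

\begin{example}
For $\Omega=[-\frac12,\frac12]^d$, restriction to $\Z^d$ is an isomorphism from $\PW_p(\Omega)$ onto $\ell_p(\Z^d)$ \cite{PP37}. The cardinal series is the expansion in an unconditional basis.
\end{example}

\begin{example}
The indicator function of a convex polytope $\Omega$ with non-empty interior is a Fourier multiplier of $L_p$. So $\PW_p(\Omega)$ is complemented in the space of a cube, and it is isomorphic to $\ell_p$ by Pe\l czy\'nski's theorem \cite{Pel60}.
\end{example}

For the unit ball $B$ in dimension $d\geq2$, this argument is ruled out by Fefferman's theorem \cite{Fef71}, which implies that $\PW_p(B)$ is not complemented in $L_p$ when $p\neq2$. But that is a statement about the position of the space in $L_p$, and it does not decide the isomorphism class: $\ell_p$ contains uncomplemented copies of itself \cite{Ros70,BDGJN77}.

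The closest earlier results exclude bases whose coefficients are point values. Marzo \cite{Mar07} deduced from Fefferman's theorem that the polynomials on the sphere have no complete interpolating families in $L_p$ for $p\neq2$. Very recently, Ortega-Cerd\`a \cite{OC26} proved that the ball has no Riesz basis of exponentials, which excludes such bases in $\PW_2(B)$; see also Wan \cite{Wan26}. To our knowledge, the question of arbitrary unconditional bases in $\PW_p(B)$, and even that of an isomorphism with $\ell_p$, has been open for every $p\in(1,\infty)\setminus\{2\}$. We answer both in the negative.

\begin{theorem}\label{thm:main}
Let $d\geq2$, let $\Omega\subset\R^d$ be the closure of a non-empty bounded open set with $C^1$ boundary, and let $1\leq p<\infty$, $p\neq2$. Then $\PW_p(\Omega)$ does not have local unconditional structure. In particular it has no unconditional basis, and it is not isomorphic to a complemented subspace of a Banach lattice.
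\end{theorem}

Local unconditional structure is meant in the sense of Gordon and Lewis \cite{GL74}; see Definition~\ref{def:u}. The theorem also excludes redundant expansions. Indeed, a space with an unconditional Schauder frame is complemented in a space with an unconditional basis \cite{CHL99}. So however densely one samples, no formula $f=\sum_j f(\bz_j)\beta_j$ with $\beta_j\in\PW_p(\Omega)$ converges unconditionally for all $f\in \PW_p(\Omega)$.

Subspaces of $\ell_p$ or $L_p$ without an unconditional basis have long been known, see for instance \cite{Sza78,Ket81,KT95}, but those examples were built for the purpose. The best known classical spaces without local unconditional structure, the Schatten classes \cite{GL74} and the disc algebra \cite{Pel74}, do not embed in $L_p$.

\subsection{Application to spaces of polynomials}
Theorem~\ref{thm:main} comes from a finite-dimensional estimate. Let $\Trig_p(\Omega)$ be the subspace of $L_p(\T^d)$ formed by the trigonometric polynomials with frequencies in $\Omega\cap\Z^d$.

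\begin{theorem}\label{thm:torus}
Let $d\geq2$, $1\leq p<\infty$ and $\kappa=\frac1{600}$. There is $c_{d,p}>0$ such that, for all $N\geq2$, the local unconditional constant of $\Trig_p(NB)$ satisfies
\[
u\big(\Trig_p(NB)\big)\geq c_{d,p}\,(\log N)^{\kappa(d-1)|\frac1p-\frac12|}.
\]
The same lower bound therefore holds for the unconditional constant of every basis of this space, and for its Banach--Mazur distance to the $\ell_p$ space of the same dimension.
\end{theorem}

We have not optimized $\kappa$. In general the growth is no faster than a power of $\log N$ (see subsection~\ref{sub:opt}). By transference we obtain two consequences.

\begin{corollary}\label{cor:manifold}
Let $\mathcal M$ be a smooth compact Riemannian manifold without boundary, of dimension $d\geq2$, and let $1\leq p<\infty$, $p\neq2$. Let $E_\lambda\subset L_p(\mathcal M)$ be the span of the eigenfunctions of $-\Delta$ with eigenvalue at most $\lambda^2$. Then $u(E_\lambda)\to\infty$ as $\lambda\to\infty$.
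\end{corollary}

A complete interpolating family would make the spaces $E_\lambda$ uniformly isomorphic to $\ell_p$ spaces. So on the sphere the corollary contains Marzo's theorem for finite $p$.

\begin{corollary}\label{cor:circle}
There is a set $\Lambda\subset\Z$ such that the space of functions in $L_p(\T)$ with spectrum in $\Lambda$ fails to have local unconditional structure for every $p\in[1,\infty)\setminus\{2\}$.
\end{corollary}

\subsection{Idea of the proof}
Take a wave packet $f$ whose frequencies lie close to a boundary point of $\Omega$. It lives on a tube normal to the boundary. Since $\Omega$ lies on one side of its tangent plane, every function of the space is, up to a modulation, holomorphic in the upper half-plane along the lines parallel to this tube.

Suppose that there is an unconditional expansion $f=\sum_j\alpha_j(f)\beta_j$. Unconditionality allows us to select a different subsum for each tube without losing control of the square function. If the tubes form a Perron tree, this forces the subsums to be almost local: where $f$ is small along its tube, so is every subsum.

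Now write $f=f_++f_-$, where $f_+$ is very small on one portion of the tube and $f_-$ on another. These two functions have to be large elsewhere, but the compression of the tree compensates for that. Sort the indices $j$ according to which of $|\alpha_j(f_+)|$ and $|\alpha_j(f_-)|$ is larger. This splits the expansion of $f$ itself into two subsums. Both are bounded and holomorphic along the tube, and each is very small on an interval. Hence both are small inside the half-plane, whereas $f$ is not.

Attaching a boundary frequency and a random sign to each tube is the argument of Y.~Meyer used in \cite{Fef71}. Extracting block-diagonal operators from an unconditional structure is a known method in Banach space theory, see \cite{Ket81,KT95}. Our planar trees are variants of Keich's \cite{Kei99}. We pass to higher dimensions by taking products of their horizontal slices, as Fern\'andez-Delgado and de la Salle do in \cite[Section~4]{FS26}. This is the source of the factor $d-1$ in Theorem~\ref{thm:torus}.

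\subsection*{Organization}
Section~\ref{sec:notation} contains the definitions. Section~\ref{sec:trees} builds one tree for $p>2$ and one for $p<2$. In Section~\ref{sec:formula} we turn an unconditional expansion into a translation-invariant reproducing formula. Section~\ref{sec:main} tests this formula on the trees. The results stated above are deduced in Section~\ref{sec:applications}.

\section{Definitions and notation}\label{sec:notation}

We fix $d\geq2$ and $p\in[1,\infty)\setminus\{2\}$, with conjugate exponent $p'$. Scalars are complex. Unless stated otherwise, the constants implicit in $\lesssim$ and $\approx$ depend only on $d$ and $p$. Points of $\R^d$ are written $\bz=(\bx,t)$ with $\bx\in\R^{d-1}$. We put $e(s)=e^{2\pi is}$, $e_\bk(\bz)=e(\bk\cdot\bz)$ and $\hat f(\bxi)=\int f(\bz)e(-\bxi\cdot\bz)\,d\bz$. Throughout,
\[
Q=[-1,1]^d,\qquad \mathcal V=[-2,2]^{d-1}\times\{1\},\qquad \eps=\tfrac1{60}.
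\]
Note that $|\bxi\cdot\bv|\leq 2d$ for $\bxi\in Q$ and $\bv\in\mathcal V$.

\subsection{Unconditional structure}

\begin{definition}\label{def:u}
The {\bf local unconditional constant} $u(X)$ of a Banach space $X$ is the infimum of the numbers $K$ with the following property. For every finite-dimensional subspace $E\subset X$ there are finitely many $\alpha_j\in E^*$ and $\beta_j\in X$ such that
\begin{equation}\label{eq:expansion}
f=\sum_j\alpha_j(f)\beta_j,\qquad \Big\|\sum_jc_j\alpha_j(f)\beta_j\Big\|\leq K\|f\|\qquad(f\in E,\ |c_j|\leq1).
\end{equation}
The space has {\bf local unconditional structure} if $u(X)<\infty$.
\end{definition}

Banach lattices and spaces with an unconditional basis have local unconditional structure \cite[Chapter~17]{DJT95}. In finite dimensions, $u(X)$ is clearly at most the unconditional constant of any basis. It is also immediate from the definition that, for operators $S:X\to Y$ and $T:Y\to X$,
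\begin{equation}\label{eq:ideal}
TS=\mathrm{id}_X\quad\Longrightarrow\quad u(X)\leq\|S\|\,\|T\|\,u(Y).
\end{equation}

\subsection{Flatness and holomorphy}
The only geometric property of $\Omega$ that we need is the following.

\begin{definition}
A compact set $\Omega\subset\R^d$ is {\bf $L$-flat} if, for every $\bv\in\mathcal V$, there is a point $\bxi_\bv$ minimizing $\bxi\cdot\bv$ on $\Omega$ such that
\[
\bxi_\bv+\{\bzeta\mid |\bzeta|\leq L,\ \bzeta\cdot\bv\geq1\}\subset\Omega .
\]
\end{definition}

This property is invariant under translations of $\Omega$.

\begin{lemma}\label{lem:flat}
The ball $NB$ is $\sqrt{N/d}$-flat. If $\Omega$ is as in Theorem~\ref{thm:main} and $L>0$, then $N\Omega$ is $L$-flat for all large $N$.
\end{lemma}

\begin{proof}
For the ball, $\bxi_\bv=-N\bv/|\bv|$. As $|\bv|\leq2d$, the condition $\bzeta\cdot\bv\geq1$ gives $|\bxi_\bv+\bzeta|^2\leq N^2-N/d+|\bzeta|^2$.

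In general, a minimizer $\bxi$ of $\bxi\cdot\bv$ on $\Omega$ is a boundary point with inner normal $\bv/|\bv|$. The boundary is compact and $C^1$. So for all small $r>0$, independently of $\bv$, we have $\bxi+\bzeta\in\Omega$ whenever $|\bzeta|\leq r$ and $\bzeta\cdot\bv\geq r/L$. Take $r=L/N$ and dilate.
\end{proof}

Holomorphy will be used through a linear form of the two-constants theorem. Let $dP(s)=\frac{ds}{\pi(1+s^2)}$ be the Poisson measure of the point $i$.

\begin{lemma}\label{lem:two}
Let $U$ be an entire function which is bounded on the closed upper half-plane. Let $I\subset\R$ be an interval, $\theta=P(I)$ and $\sigma>0$. Then
\[
|U(i)|\leq\sigma^{\theta-1}\int_I|U|\,dP+\sigma^\theta\int_\R|U|\,dP .
\]
\end{lemma}

\begin{proof}
Let $W$ equal $\sigma^{\theta-1}$ on $I$ and $\sigma^\theta$ elsewhere, so that $\int\log W\,dP=0$. By subharmonicity and Jensen's inequality,
\[
\log|U(i)|\leq\int\log(|U|W)\,dP\leq\log\int|U|W\,dP.\qedhere
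\]
\end{proof}

\section{Two Perron trees}\label{sec:trees}

For $0<\delta<1$, a \emph{$\delta$-tube} is an infinite tube
\[
R=\big\{(\bx,t)\mid \|\bx-\bx_R-t\bu_R\|_\infty\leq\delta/2\big\}
\]
whose direction $\bv_R=(\bu_R,1)$ belongs to $\mathcal V$. To a non-empty finite family $\mathcal R$ of $\delta$-tubes we associate the functions
\[
m=\sum_{R\in\mathcal R}1_R,\qquad \Psi(t)=\int_{\R^{d-1}}m(\bx,t)^{p/2}\,d\bx .
\]
We want $\Psi$ to be much larger near $t=0$ than elsewhere. For $p>2$ the tubes should therefore overlap near $t=0$ and be disjoint elsewhere. For $p<2$ it is the other way round.

\begin{definition}\label{def:compressed}
Let $0<\eta<1$. The family $\mathcal R$ is {\bf $\eta$-compressed with constant $C_0$} if there is an interval $I_0\subset[-\eps,\eps]$ such that the number $Z=\int_{I_0}\Psi$ satisfies:
\begin{enumerate}[(a)]
\item $\int_{-\eps}^{\eps}\Psi\leq C_0Z$;
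\item $\Psi(t)\leq C_0Z\min\big(1,\eta^p(1+|t|)^d\big)$ for $|t|\geq\eps$;
\item if $p<2$, the tubes are pairwise disjoint in $\R^{d-1}\times I_0$.
\end{enumerate}
\end{definition}

Both trees come from one family of linear forms. Let $n\geq2$, and put
\[
\rho=\frac{n}{2(n+1)},\qquad s_j=\frac{4j}n-2,\qquad
\ell_\omega(a,b)=\sum_{j=1}^n\omega_j\rho^j(a-s_jb)\qquad(\omega\in\{0,1\}^n).
\]
We have $2^{-n}/3\leq\rho^n\leq2^{-n}$. Taking $\rho$ slightly below $\frac12$ is what separates the tubes on both sides of the region where they overlap.

\begin{lemma}\label{lem:digits}
Let $(a,b)\in\R^2\setminus\{0\}$ and $0<\delta\leq2^{-n}$.
\begin{enumerate}[(i)]
\item If $|a|\geq6|b|$, then $|\ell_\omega(a,b)-\ell_{\omega'}(a,b)|\geq\frac23|a|\rho^n$ for $\omega\neq\omega'$.
\item If $|a|\leq|b|$, the union of the intervals of length $\delta$ centred at the points $\ell_\omega(a,b)$ has measure at most $(8|b|+3)/n$.
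\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_j=\rho^j|a-s_jb|$. In case (i) we have $|a-s_jb|\geq\frac23|a|\geq4|b|$. Hence $|a-s_{j+1}b|\leq(1+\frac1n)|a-s_jb|$, that is, $c_{j+1}\leq c_j/2$. If $\omega$ and $\omega'$ first differ at position $j$, the two points are at distance at least $c_j-c_{j+1}-\dots-c_n\geq c_n\geq\frac23|a|\rho^n$.

In case (ii), choose the integer $k\in[0,3n/4]$ with $s_k\leq a/b<s_{k+1}$. Then
\[
\sum_{j>k}c_j\leq\frac{4|b|}n\sum_{j>k}(j-k)2^{-j}\leq\frac{8|b|}n\,2^{-k}.
\]
Grouping the $\omega$ by their first $k$ digits, we bound the measure by $8|b|/n+2^k\delta$. Finally, $2^k\delta\leq2^{-n/4}\leq3/n$.
\end{proof}

\begin{proposition}\label{prop:tree}
For every $n\geq2$ there is a family of $\delta$-tubes, with $\delta\approx2^{-n}$, which is $\eta$-compressed for
\[
\eta=n^{-(d-1)|\frac1p-\frac12|},
\]
with a constant depending only on $d$ and $p$.
\end{proposition}

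\begin{proof}
Let $\delta=\eps\rho^n/2$. Put $\gamma_\omega(t)=\ell_\omega(t,\eps/6)$ if $p>2$, and $\gamma_\omega(t)=\ell_\omega(\eps,t)$ if $p<2$. These are affine functions with slopes in $[-2,2]$. We take the $2^{n(d-1)}$ tubes
\[
\big\{(\bx,t)\mid |x_l-\gamma_{\omega^l}(t)|\leq\delta/2\text{ for }1\leq l\leq d-1\big\},\qquad \omega^1,\dots,\omega^{d-1}\in\{0,1\}^n.
\]
For every $t$, the integral $\int m(\bx,t)\,d\bx$ equals $V=(2^n\delta)^{d-1}\approx1$. The support $\Sigma_t$ of $m(\cdot,t)$ is the $(d-1)$-fold product of the union of intervals considered in Lemma~\ref{lem:digits}.

Suppose that $p>2$, and take $I_0=[-\eps,\eps]$. Condition (a) is trivial. For $|t|\leq\eps/6$, part (ii) of the lemma gives $|\Sigma_t|\lesssim n^{1-d}$. By H\"older's inequality,
\[
\Psi(t)\geq V^{p/2}|\Sigma_t|^{1-p/2}\gtrsim\eta^{-p},
\]
and so $Z\gtrsim\eta^{-p}$. For $|t|\geq\eps$ the tubes are disjoint by part (i). Thus $\Psi(t)=V\lesssim\eta^pZ$, which gives (b).

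Suppose that $p<2$, and take $I_0=[-\eps/6,\eps/6]$. Part (i) gives (c), and hence $Z=\eps V/3\approx1$. Since $m$ takes integer values, $m^{p/2}\leq m$ and $\Psi\leq V$ everywhere. This gives (a) and the first bound in (b). For $|t|\geq\eps$, part (ii) and H\"older's inequality give
\[
\Psi(t)\leq V^{p/2}|\Sigma_t|^{1-p/2}\lesssim\eta^p(1+|t|)^d.\qedhere
\]
\end{proof}

\section{A reproducing formula}\label{sec:formula}

In this section and the next, $\Omega\subset\R^d$ is compact and $K>u(\Trig_p(\Omega))$. We call a Schwartz function $f$ on $\R^d$ \emph{admissible} if $\supp\hat f+Q\subset\Omega$.

Fix a real even Schwartz function $\psi$ with $\supp\hat\psi\subset Q$ and $\sum_{\bk\in\Z^d}\hat\psi(\bxi+\bk)^2=1$. Its integer translates are orthonormal in $L_2(\R^d)$.

An unconditional basis need not have any symmetry. We restore translation invariance by using all its translates at once.

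\begin{lemma}\label{lem:formula}
There are finitely many Schwartz functions $a_j,b_j$, with $\supp\hat b_j\subset\Omega+Q$, such that the operators
\[
A_jf(\by)=\int f(\by+\bz)a_j(\bz)\,d\bz,\qquad B_jg(\by)=\int g(\by+\bz)b_j(\bz)\,d\bz
\]
have the following properties. If $f$ is admissible and $g$ is bounded with compact support, then
\begin{equation}\label{eq:reproduce}
\int fg=\sum_j\int A_jf\;B_jg
\end{equation}
and
\begin{equation}\label{eq:bracket}
[f,g]:=\sum_j\int|A_jf|\,|B_jg|\lesssim K\|f\|_p\|g\|_{p'}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\alpha_j,\beta_j$ as in \eqref{eq:expansion}, with $E=X=\Trig_p(\Omega)$. Write $\alpha_j(h)=\int_{\T^d}h\tilde\alpha_j$ for a trigonometric polynomial $\tilde\alpha_j$. We set $a_j=\psi\tilde\alpha_j$ and $b_j=\psi\beta_j$, so that $\supp\hat b_j\subset\Omega+Q$.

For $\by\in\R^d$, consider the periodic function
\[
f_\by(\bz)=\sum_{\bk\in\Z^d}\psi(\bz+\bk)f(\by+\bz+\bk),
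\]
and define $g_\by$ in the same way. The Fourier coefficients of $f_\by$ are the values on $\Z^d$ of the Fourier transform of $\psi f(\by+\cdot)$. Since $f$ is admissible, $f_\by\in\Trig_p(\Omega)$. Moreover $A_jf(\by)=\alpha_j(f_\by)$ and $B_jg(\by)=\int_{\T^d}\beta_jg_\by$. So \eqref{eq:expansion} gives
\begin{align*}
\sum_jA_jf(\by)B_jg(\by)&=\int_{\T^d}f_\by g_\by=\sum_\bk\int_{\R^d}\psi(\bz+\bk)\psi(\bz)f(\by+\bz+\bk)g(\by+\bz)\,d\bz,\\
\sum_j|A_jf(\by)|\,|B_jg(\by)|&\leq K\|f_\by\|_{L_p(\T^d)}\|g_\by\|_{L_{p'}(\T^d)}.
\end{align*}
Integrate both lines in $\by$. In the first, only $\bk=0$ contributes, by orthonormality, and we get \eqref{eq:reproduce}. For the second, note that $\sum_\bk|\psi(\bz+\bk)|$ is bounded. By Minkowski's inequality, the function $(\by,\bz)\mapsto f_\by(\bz)$ has norm $\lesssim\|f\|_p$ in $L_p(\R^d\times\T^d)$, and similarly for $g$ in $L_{p'}$. H\"older's inequality gives \eqref{eq:bracket}.
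\end{proof}

The operators $A_j$ and $B_j$ commute with translations. Therefore
\begin{equation}\label{eq:invariance}
[f(\cdot+\bz),g(\cdot+\bz)]=[f,g]\qquad(\bz\in\R^d).
\end{equation}
Because of the absolute values in its definition, $[f,g]$ also satisfies a square function estimate.

\begin{lemma}\label{lem:square}
Let $(f_R)$ and $(g_R)$ be finite families, with $f_R$ admissible and $g_R$ bounded with compact support. If $p=1$, assume that the $g_R$ have disjoint supports. Then
\[
\sum_R[f_R,g_R]\lesssim K\,\Big\|\Big(\sum_R|f_R|^2\Big)^{1/2}\Big\|_p\,\Big\|\Big(\sum_R|g_R|^2\Big)^{1/2}\Big\|_{p'}.
\]
\end{lemma}

\begin{proof}
Let $r_R,r_R'$ be independent random signs. By the Cauchy--Schwarz and Khintchine inequalities, followed by \eqref{eq:bracket},
\begin{align*}
\sum_R[f_R,g_R]&\leq\sum_j\int\Big(\sum_R|A_jf_R|^2\Big)^{1/2}\Big(\sum_R|B_jg_R|^2\Big)^{1/2}\\
&\lesssim\mathbf E\Big[\sum_Rr_Rf_R,\sum_Rr'_Rg_R\Big]
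\lesssim K\,\mathbf E\Big\|\sum_Rr_Rf_R\Big\|_p\,\mathbf E\Big\|\sum_Rr'_Rg_R\Big\|_{p'}.
\end{align*}
Khintchine's inequality bounds each expectation by the norm of the corresponding square function when the exponent is finite. When $p'=\infty$, the two are equal because the supports are disjoint.
\end{proof}

\section{The main estimate}\label{sec:main}

\begin{theorem}\label{thm:estimate}
There is a constant $C_d$ with the following property. Suppose that there is a family of $\delta$-tubes which is $\eta$-compressed with constant $C_0$. If $\Omega$ is $L$-flat with $L\geq C_d(\delta^{-1}+|\log\eta|)$, then
\[
u\big(\Trig_p(\Omega)\big)\geq c\,\eta^{-1/600},
\]
where $c>0$ depends only on $d$, $p$ and $C_0$.
\end{theorem}

Let $\mathcal R$, $m$, $I_0$ and $Z$ be as in Definition~\ref{def:compressed}. In this section, implicit constants may also depend on $C_0$. Let $M\geq1$ be the integer such that $8^{M-1}<\eta^{-1}\leq8^M$.

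\subsection{The test functions}
Fix a Schwartz function $\chi\geq0$ on $\R^{d-1}$ with $\chi\geq1$ on $[-\frac12,\frac12]^{d-1}$ and $\supp\hat\chi\subset[-1,1]^{d-1}$. For $R\in\mathcal R$, put
\[
\chi_R(\bx,t)=\chi\Big(\frac{\bx-\bx_R-t\bu_R}{\delta}\Big),\qquad h_R=\bxi_{\bv_R}\cdot\bv_R,\qquad\bzeta_R=\bxi_{\bv_R}+(0,\dots,0,2d+2).
\]
Let $w_R$ be the function equal to $m^{p/2-1}$ on $R\cap(\R^{d-1}\times I_0)$ and to $0$ elsewhere. On the set where $t\in I_0$ and $m\geq1$, we have $\sum_Rw_R=m^{p/2}$ and $\sum_Rw_R^2=m^{p-1}$. Hence
\begin{equation}\label{eq:weights}
\sum_R\int w_R=Z,\qquad\Big\|\Big(\sum_Rw_R^2\Big)^{1/2}\Big\|_{p'}=Z^{1/p'}.
\end{equation}

A \emph{profile} is a Schwartz function $F$ on $\R$ with $\supp\hat F\subset[-1,2M+1]$. For a profile $F$ and $s\in\R$, define
\[
f_R^F(\bz)=e(\bzeta_R\cdot\bz)F(t)\chi_R(\bz),\qquad g_R(\bz)=e(-\bzeta_R\cdot\bz)w_R(\bz),\qquad g_{R,s}(\bz)=g_R(\bz-s\bv_R).
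\]

\begin{lemma}\label{lem:local}
The functions $f_R^F$ are admissible, and for every $s\in\R$,
\begin{align}
\sum_R[f_R^F,g_{R,s}]&\lesssim KZ\big(\|F\|_\infty+\|F\|_p\big),\label{eq:global}\\
\sum_R[f_R^F,g_{R,s}]&\lesssim KZ\Big(\sup_{|t-s|\leq\eps}|F(t)|+\eta\,\big\|(1+|t-s|)^dF(t)\big\|_{L_p(dt)}\Big).\label{eq:local}
\end{align}
\end{lemma}

\begin{proof}
The Fourier transform of $F(t)\chi_R$ is supported on points $\bxi$ whose first $d-1$ coordinates are at most $\delta^{-1}$ in modulus and which satisfy $\bxi\cdot\bv_R\in\supp\hat F$. So every point of $\supp\widehat{f_R^F}+Q$ has the form $\bxi_{\bv_R}+\bzeta$, where
\[
\bzeta\cdot\bv_R\geq(2d+2)-1-2d=1
\]
and $|\bzeta|$ is at most a dimensional constant times $\delta^{-1}+M$. Since $M\leq1+|\log\eta|$, we have $|\bzeta|\leq L$ if $C_d$ is large enough. Flatness then shows that $f_R^F$ is admissible.

The function $\chi_R$ is invariant under translation by $s\bv_R$. Hence $f_R^F(\cdot+s\bv_R)$ is a unimodular multiple of $f_R^{F(\cdot+s)}$, and \eqref{eq:invariance} gives
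\[
[f_R^F,g_{R,s}]=[f_R^{F(\cdot+s)},g_R].
\]
A translate of a profile is a profile, so we may assume that $s=0$.

Bound $\chi$ by $\sum_{\bk\in\Z^{d-1}}c_\bk1_{\bk+[-1/2,1/2]^{d-1}}$, with $c_\bk\geq0$ summable. By Minkowski's inequality,
\[
\Big(\sum_R|f_R^F(\bx,t)|^2\Big)^{1/2}\leq|F(t)|\sum_\bk c_\bk\,m(\bx-\delta\bk,t)^{1/2}.
\]
The $L_p$ norm of the right-hand side is $\lesssim(\int|F|^p\Psi)^{1/p}$. Lemma~\ref{lem:square} applies, thanks to (c) when $p=1$. With \eqref{eq:weights} it yields
\[
\sum_R[f_R^F,g_R]\lesssim KZ^{1/p'}\Big(\int_\R|F|^p\Psi\Big)^{1/p}.
\]
Use (a) for $|t|\leq\eps$. For $|t|\geq\eps$, the two bounds in (b) give \eqref{eq:global} and \eqref{eq:local} respectively.
\end{proof}

We now choose three profiles. Fix a non-zero Schwartz function $\phi$ on $\R$ with $\hat\phi\geq0$ and $\supp\hat\phi\subset[-1,1]$. It extends to an entire function, and
\begin{equation}\label{eq:phi}
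\operatorname{Re}\phi(t+i)=\int\hat\phi(\tau)e^{-2\pi\tau}\cos(2\pi\tau t)\,d\tau\gtrsim1\qquad(|t|\leq\eps).
\end{equation}
Let $I_+=[-\eps,\eps]$ and $I_-=\frac12+I_+$.

\begin{lemma}\label{lem:split}
There are profiles $F_+,F_-$ such that $\phi=F_++F_-$ and
\[
\sum_R[f_R^{F_\pm},g_{R,s}]\lesssim KZ\eta^{1/3}\qquad(s\in I_\pm).
\]
\end{lemma}

\begin{proof}
Consider the identity
\[
1=\sum_{k=0}^{2M}\binom{2M}k\Big(\frac{1-e(t)}2\Big)^k\Big(\frac{1+e(t)}2\Big)^{2M-k}.
\]
Let $q_+$ be the sum of the terms with $k\geq M$, and $q_-$ the sum of the others. Their frequencies lie in $\{0,\dots,2M\}$, so $F_\pm=\phi q_\pm$ are profiles. We have
\[
|q_+(t)|\leq4^M|\sin\pi t|^M,\qquad|q_-(t)|\leq4^M|\cos\pi t|^M.
\]
In particular $|q_\pm|\leq4^M$ everywhere. Since $2\pi\eps<\frac18$, we also have $|q_\pm|\leq2^{-M}$ within distance $\eps$ of $I_\pm$. For $s\in I_\pm$, \eqref{eq:local} therefore gives the bound $KZ(2^{-M}+4^M\eta)$, up to a constant. This is $\lesssim KZ\eta^{1/3}$ by the choice of $M$.
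\end{proof}

\subsection{Splitting the expansion}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
For each $R$ and $j$, partition $\R^d$ into
\[
D_{R,j}^+=\big\{\by\mid|A_jf_R^{F_+}(\by)|\geq|A_jf_R^{F_-}(\by)|\big\}\quad\text{and}\quad D_{R,j}^-=\R^d\setminus D_{R,j}^+.
\]
Since $f_R^\phi=f_R^{F_+}+f_R^{F_-}$, we have $|A_jf_R^\phi|\leq2|A_jf_R^{F_\pm}|$ on $D_{R,j}^\pm$. For $s\in\R$, put
\[
U_R^\pm(s)=e\big((2d-h_R)s\big)\sum_j\int_{D_{R,j}^\pm}A_jf_R^\phi\;B_jg_{R,s}.
\]
Then $|U_R^\pm(s)|$ is bounded both by $[f_R^\phi,g_{R,s}]$ and by $2[f_R^{F_\pm},g_{R,s}]$. So \eqref{eq:global} and Lemma~\ref{lem:split} give
\begin{equation}\label{eq:boundary}
\sum_R|U_R^\pm(s)|\lesssim KZ\quad(s\in\R),\qquad\sum_R|U_R^\pm(s)|\lesssim KZ\eta^{1/3}\quad(s\in I_\pm).
\end{equation}

Next we use the fact that the vectors $\beta_j$ belong to the space $\Trig_p(\Omega)$. By a change of variable and Fourier inversion,
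\[
e\big((2d-h_R)s\big)B_jg_{R,s}(\by)=\iint g_R(\by+\bz)\,\hat b_j(\bxi)\,e(\bxi\cdot\bz)\,e\big(s(\bxi\cdot\bv_R-h_R+2d)\big)\,d\bxi\,d\bz .
\]
On the compact set $\supp\hat b_j\subset\Omega+Q$ we have $\bxi\cdot\bv_R-h_R+2d\geq0$, because $h_R$ is the minimum of $\bxi\cdot\bv_R$ on $\Omega$. The right-hand side is thus an entire function of $s$. It is locally bounded uniformly in $\by$, and it is bounded by $\|g_R\|_1\|\hat b_j\|_1$ on the closed upper half-plane. The functions $A_jf_R^\phi$ are integrable, and the sets $D^\pm_{R,j}$ do not depend on $s$. It follows that each $U_R^\pm$ extends to an entire function, bounded on the closed upper half-plane.

Both intervals $I_\pm$ lie in $[-1,1]$, so $P(I_\pm)\geq\eps/\pi>\frac1{200}$. Apply Lemma~\ref{lem:two} to $U_R^\pm$ with $I=I_\pm$ and $\sigma=\eta^{1/3}$, and sum over $R$. By \eqref{eq:boundary},
\begin{equation}\label{eq:upper}
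\sum_R\big(|U_R^+(i)|+|U_R^-(i)|\big)\lesssim KZ\eta^{1/600}.
\end{equation}

On the other hand, $\bzeta_R\cdot\bv_R=h_R+2d+2$. For real $s$, the reproducing formula \eqref{eq:reproduce} gives
\[
U_R^+(s)+U_R^-(s)=e\big((2d-h_R)s\big)\int f_R^\phi\,g_{R,s}=e\big((4d+2)s\big)\int\phi(t+s)\chi_R(\bz)w_R(\bz)\,d\bz .
\]
The first and last expressions are entire, so they agree at $s=i$. Where $w_R>0$ we have $\chi_R\geq1$ and $|t|\leq\eps$. By \eqref{eq:phi} and \eqref{eq:weights},
\[
\sum_R\operatorname{Re}\big(U_R^+(i)+U_R^-(i)\big)\gtrsim\sum_R\int w_R=Z.
\]
Comparing this with \eqref{eq:upper}, and noting that $Z>0$ by (a), we obtain $K\gtrsim\eta^{-1/600}$. This holds for every $K>u(\Trig_p(\Omega))$.
\end{proof}

\section{Applications to the basis problem}\label{sec:applications}

\subsection{Trigonometric polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Since $u\geq1$, we may assume that $p\neq2$ and that $N$ is large. Take the family of Proposition~\ref{prop:tree} with $n=\lfloor\frac14\log_2N\rfloor$. Then $\delta^{-1}+|\log\eta|\lesssim N^{1/4}$, while $NB$ is $\sqrt{N/d}$-flat by Lemma~\ref{lem:flat}. So Theorem~\ref{thm:estimate} applies and gives the stated bound. The assertion on the Banach--Mazur distance follows from \eqref{eq:ideal}.
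\end{proof}

\subsection{Transference}
The remaining results follow by placing approximate copies of $\Trig_p(\Omega)$ in other spaces. The maps are the usual ones in the transference of multipliers, compare \cite{dL65,KST82}.

\begin{lemma}\label{lem:transfer}
Let $\Omega\subset\R^d$ be compact, and let $Y_\nu\subset L_p(\mu_\nu)$, $\nu\geq1$, be closed subspaces. Let $J_\nu$ and $J'_\nu$ be linear maps from the trigonometric polynomials on $\T^d$ to $L_p(\mu_\nu)$ and $L_{p'}(\mu_\nu)$ respectively. Assume that, for some constant $A$, the following hold as $\nu\to\infty$.
\begin{enumerate}[(i)]
\item For all trigonometric polynomials $f,g$,
\[
\limsup\|J_\nu f\|_p\leq A\|f\|_p,\quad\limsup\|J'_\nu g\|_{p'}\leq A\|g\|_{p'},\quad\int J_\nu f\,J'_\nu g\,d\mu_\nu\to\int_{\T^d}fg.
\]
\item For $\bk\in\Z^d\cap\Omega$, the distance from $J_\nu e_\bk$ to $Y_\nu$ tends to $0$.
\item For $\bk\in\Z^d\setminus\Omega$, the norm of the functional $y\mapsto\int y\,J'_\nu e_{-\bk}\,d\mu_\nu$ on $Y_\nu$ tends to $0$.
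\end{enumerate}
Then $u(\Trig_p(\Omega))\leq A^2\liminf u(Y_\nu)$.
\end{lemma}

\begin{proof}
The space $X=\Trig_p(\Omega)$ is finite-dimensional. By (i) and (ii), there are operators $S_\nu:X\to Y_\nu$ with $\|S_\nu-J_\nu|_X\|\to0$ and $\limsup\|S_\nu\|\leq A$. Define $T_\nu:Y_\nu\to X$ by
\[
T_\nu y=\sum_{\bk\in\Z^d\cap\Omega}\Big(\int y\,J'_\nu e_{-\bk}\,d\mu_\nu\Big)e_\bk .
\]
By (i), the $T_\nu$ are uniformly bounded and $T_\nu S_\nu\to\mathrm{id}_X$.

Let $y_\nu$ belong to the unit ball of $Y_\nu$, and suppose that $T_\nu y_\nu\to h$ along a subsequence. By (iii), along that subsequence $\int y_\nu J'_\nu g\,d\mu_\nu\to\int hg$ for every trigonometric polynomial $g$. Hence $|\int hg|\leq A\|g\|_{p'}$, and so $\|h\|_p\leq A$. This shows that $\limsup\|T_\nu\|\leq A$. We conclude by applying \eqref{eq:ideal} to $S_\nu$ and $(T_\nu S_\nu)^{-1}T_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
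Let $n\geq2$. By Lemma~\ref{lem:flat}, Proposition~\ref{prop:tree} and Theorem~\ref{thm:estimate}, there is $N$ such that every translate $\Omega'$ of $N\Omega$ satisfies
\[
u\big(\Trig_p(\Omega')\big)\gtrsim n^{\kappa(d-1)|\frac1p-\frac12|}.
\]
As $\partial\Omega$ has measure zero, we can choose $\Omega'$ with no point of $\Z^d$ on its boundary. A dilation and a modulation show that $\PW_p(\Omega')$ is isometric to $\PW_p(\Omega)$.

We apply Lemma~\ref{lem:transfer} to $\Omega'$, with $Y_\nu=\PW_p(\Omega')$ and
\[
J_\nu f(\bz)=\nu^{-d/p}\psi(\bz/\nu)f(\bz),\qquad J'_\nu g(\bz)=\nu^{-d/p'}\psi(\bz/\nu)g(\bz).
\]
If $H$ is continuous and periodic, then $H(\nu\,\cdot)$ converges weak-$*$ to its mean value. Since $\int\psi^2=1$, this gives (i) with $A=\max(\|\psi\|_p,\|\psi\|_{p'})$. The spectrum of $\psi(\cdot/\nu)e_\bk$ lies in $\bk+Q/\nu$. For large $\nu$, this cube is contained in $\Omega'$ if $\bk\in\Omega'$ and is disjoint from $\Omega'$ otherwise. This gives (ii) and (iii).

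Thus $u(\PW_p(\Omega))\gtrsim n^{\kappa(d-1)|1/p-1/2|}$ for every $n$, which means that $u(\PW_p(\Omega))=\infty$. The other assertions follow from \eqref{eq:ideal} and the facts recalled before it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
We use the following estimate \cite[Corollary~2.2]{BGT04}. For $\varphi\in C_c^\infty(\R)$ and $1\leq q\leq\infty$,
\begin{equation}\label{eq:BGT}
\sup_{0<h\leq1}\|\varphi(-h^2\Delta)\|_{L_q(\mathcal M)\to L_q(\mathcal M)}<\infty .
\end{equation}
Fix $N\geq2$ with $N^2\notin\Z$, and a real function $\vartheta\in C_c^\infty(\R^d)$ with $\int\vartheta^2=1$. In normal coordinates around a point of $\mathcal M$, put for large $\lambda$
\[
J_\lambda f(\bz)=\lambda^{d/(2p)}\,\vartheta(\lambda^{1/2}\bz)\,f\Big(\frac{\lambda\bz}{2\pi N}\Big).
\]
Define $J'_\lambda$ by the same formula with $p'$ in place of $p$. We check the hypotheses of Lemma~\ref{lem:transfer} for $NB$ and the spaces $E_\lambda$, along any sequence $\lambda\to\infty$. Condition (i) holds as in the previous proof, with $A$ independent of $N$.

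Let $\bk\in\Z^d$, $\mu=|\bk|^2/N^2\neq1$ and $H=-\lambda^{-2}\Delta$. Direct differentiation shows that $\|(H-\mu)J_\lambda e_\bk\|_p$ and $\|(H-\mu)J'_\lambda e_{-\bk}\|_{p'}$ are $O(\lambda^{-1/2})$. Suppose that $\varphi\in C_c^\infty(\R)$ vanishes at $\mu$. Applying \eqref{eq:BGT} to $\varphi(x)/(x-\mu)$, we get
\begin{equation}\label{eq:vanish}
\|\varphi(H)J_\lambda e_\bk\|_p\to0,\qquad\|\varphi(H)J'_\lambda e_{-\bk}\|_{p'}\to0.
\end{equation}

If $\mu>1$, take such a $\varphi$ which is real and equal to $1$ on $[0,1]$. For $y\in E_\lambda$ we have $\int y\,J'_\lambda e_{-\bk}=\int y\,\varphi(H)J'_\lambda e_{-\bk}$, and (iii) follows.

If $\mu<1$, take $\varphi_0\in C_c^\infty((-1,1))$ equal to $1$ near $[0,\mu]$, and let $\varphi_1(x)=\varphi_0(x/2)-\varphi_0(x)$. Then $\varphi_0(H)J_\lambda e_\bk\in E_\lambda$, and
\[
J_\lambda e_\bk-\varphi_0(H)J_\lambda e_\bk=\sum_{l\geq0}\varphi_1(2^{-l}H)J_\lambda e_\bk .
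\]
Each term tends to $0$ in $L_p$ by \eqref{eq:vanish}. By \eqref{eq:BGT} applied to $\varphi_1(x)/x$, the norm of the $l$-th term is $O(2^{-l}\|HJ_\lambda e_\bk\|_p)=O(2^{-l})$, uniformly in $\lambda$. So the sum tends to $0$, which is (ii).

Hence $\liminf_{\lambda\to\infty}u(E_\lambda)\geq A^{-2}u(\Trig_p(NB))$. Let $N\to\infty$ and use Theorem~\ref{thm:torus}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
Take $d=2$. For integers $2\leq N\leq\nu$, choose $m_{N,\nu}\in\Z$ so that the intervals $m_{N,\nu}+[-2\nu^2,2\nu^2]$ are pairwise disjoint. Let
\[
\Lambda=\big\{m_{N,\nu}+k_1+\nu k_2\mid 2\leq N\leq\nu,\ \bk\in\Z^2\cap NB\big\},
\]
and let $Y\subset L_p(\T)$ be the space of functions with spectrum in $\Lambda$. Fix $N$, and put
\[
J_\nu f(t)=e(m_{N,\nu}t)f(t,\nu t),\qquad J'_\nu g(t)=e(-m_{N,\nu}t)g(t,\nu t).
\]
The curves $t\mapsto(t,\nu t)$ equidistribute in $\T^2$, so condition (i) of Lemma~\ref{lem:transfer} holds with $A=1$. For fixed $\bk\in\Z^2$ and large $\nu$, the integer $m_{N,\nu}+k_1+\nu k_2$ belongs to $\Lambda$ exactly when $\bk\in NB$. This gives (ii) and (iii). Thus $u(Y)\geq u(\Trig_p(NB))$ for every $N$, and Theorem~\ref{thm:torus} concludes the proof.
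\end{proof}

\subsection{On the optimality of Theorem~\ref{thm:torus}}\label{sub:opt}

Let $d=2$ and $\frac43\leq p\leq4$. C\'ordoba \cite{Cor79} showed that a smooth radial multiplier adapted to the $r$-neighbourhood of the unit circle has norm at most a power of $|\log r|$ on $L_p(\R^2)$. The numbers $|\bk|^2$ are integers. So on $\Z^2$ the indicator function of $NB$ agrees with a sum of one smooth bump and $O(\log N)$ dilates of such multipliers, all with $r\gtrsim N^{-2}$. By de Leeuw's theorem \cite{dL65}, the Fourier projection onto $\Trig_p(NB)$ has norm at most a power of $\log N$. With \eqref{eq:ideal} and Theorem~\ref{thm:torus}, this gives
\[
(\log N)^{\kappa|\frac1p-\frac12|}\lesssim u\big(\Trig_p(NB)\big)\lesssim(\log N)^C .
\]
We do not know the exact exponent.

For $p>\frac{2d}{d-1}$ the growth is polynomial instead. Replace the tree by the $\delta$-tubes with $\bx_R=0$ and $\bu_R\in(2\delta/\eps)\Z^{d-1}\cap[-1,1]^{d-1}$. They are disjoint for $|t|\geq\eps$, so $\Psi(t)\approx1$ there. They all contain the cube $\frac\delta4Q$, so $\int_{-\eps}^\eps\Psi\gtrsim\delta^{d-(d-1)p/2}$. This family is therefore $\eta$-compressed with $\eta=\delta^{\frac{d-1}2-\frac dp}$. Taking for $\delta$ a large constant multiple of $N^{-1/2}$ in Theorem~\ref{thm:estimate}, we obtain
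\[
u\big(\Trig_p(NB)\big)\gtrsim N^{\frac\kappa2(\frac{d-1}2-\frac dp)}.
\]
In the plane, and for $p>2$, the change from polylogarithmic to polynomial growth thus occurs exactly at $p=4$.

\end{document}
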